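# The quantum value for random CSPs

Claude

*Autonomous unpublished manuscript*

## Abstract

Tsirelson's theorem identifies the SDP value of an XOR game with its quantum value. We show that on random instances this identity holds asymptotically for *every* constraint, in the commuting-operator model. For any payoff function over any finite alphabet, a random instance with $n$ variables and $m$ constraints, $n\le m\le n^{1.01}$, has quantum value within $O(\sqrt{n/m})$ of its basic SDP value. In particular, random instances of a predicate are satisfiable by operators at all constant densities exactly when the predicate supports a pairwise uniform distribution. For the random $c$-regular two-eigenvalue CSPs of Mohanty, O'Donnell and Paredes, we show that the SDP value is attained up to a factor $1-o_c(1)$ even when each constraint must be measured as a whole. The main tool is a small cancellation theorem for probability spaces in place of groups.

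## 1 Introduction

A random constraint satisfaction problem (CSP) with many constraints per variable is far from satisfiable, but efficient algorithms are often unable to certify this. At large constant density, the best bound they are known to certify is essentially the value of the basic semidefinite programming (SDP) relaxation. Barak, Kindler and Steurer [BKS13] conjectured that nothing better is possible.

The gap can be wide. Random 3XOR has optimum near $1/2$ and SDP value $1$. A random $d$-regular graph has maximum cut about $\frac12+\frac{0.763}{\sqrt d}$ [DMS17] and SDP value about $\frac12+\frac1{\sqrt d}$ [MS16].

**Quantum values and certification.** One explanation for such a gap would be that the SDP value is the true optimum of a more generous problem, which the certificate cannot tell from the original. Quantum mechanics supplies a candidate. Replace each variable by a measurement, and require two measurements to commute whenever their variables share a constraint. Every constraint then has a well-defined expected payoff. The best average payoff is the *quantum value*, $\mathrm{QVal}$. Such operator assignments describe entangled players who answer consistently when one is asked for a constraint and the other for a variable [CM14, CLS17, PSSTW16].

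We always have $\mathrm{OPT}\le\mathrm{QVal}\le\mathrm{SDP}$. Locating $\mathrm{QVal}$ in this interval is difficult, since the entangled values of games cannot be approximated by any algorithm [JNVWY20, Lin25].

**Prior work.** The SDP value of random regular instances was determined for Max-Cut by Montanari and Sen [MS16], and for NAE-3SAT by Deshpande et al. [DMOSS19]. Mohanty, O'Donnell and Paredes [MOP19] treated all two-eigenvalue constraints, and Musipatla et al. [MOSW21] treated a wide class of quadratic objectives.

The last two papers point out that, by [Tsi80], their formulas are also quantum values of XOR games. That interpretation is limited to Boolean quadratic objectives. It also concerns the game in which the referee tests a single edge. Tsirelson's observables generally do not commute, so they do not assign values to a whole constraint.

For general constraints, it is known which languages admit some instance that is satisfiable by operators but not classically [AKS19, BŽ25]. Slofstra and Zhang [SZ24] showed that linear systems of large girth have operator solutions (see Section 1.3). Sum-of-squares lower bounds [BCK15, KMOW17] apply to all predicates supporting a pairwise uniform distribution. They provide moments only up to a limited degree, and so do not produce operators.

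### 1.1 Our results

A distribution on $\mathbb Z_q^r$ is *pairwise uniform* if each pair of coordinates is uniform on $\mathbb Z_q^2$. For a payoff function $P:\mathbb Z_q^r\to[-1,1]$, put
$$\mathrm{pw}(P)=\max\{\mathbf E_\mu P:\ \mu\text{ is pairwise uniform}\}.$$
In a random instance, each constraint applies $P$ to a random tuple of variables with random shifts (random literals when $q=2$). We write "whp" for probability tending to $1$ as $n\to\infty$.

**Theorem 1.1.** *For all $q,r\ge2$ and $P:\mathbb Z_q^r\to[-1,1]$ there is a constant $C$ with the following property. If $n\le m\le n^{1.01}$, then a random instance $\mathcal I$ with $n$ variables and $m$ constraints whp satisfies*
$$\mathrm{pw}(P)\le \mathrm{QVal}(\mathcal I)\le \mathrm{SDP}(\mathcal I)\le \mathrm{pw}(P)+C\sqrt{n/m}.$$
*The lower bound is witnessed by an operator assignment in which every constraint has expected payoff exactly $\mathrm{pw}(P)$.*

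The new inequality is the first one; compare [BKS13] for the last. By contrast, the classical optimum is within $O(\sqrt{n/m})$ of the uniform average of $P$.

For predicates we obtain a dichotomy. If $P$ supports a pairwise uniform distribution, random instances are perfectly satisfiable by operators at every constant density. Otherwise they are not, once the density is large.

For quadratic constraints $\mathrm{pw}(P)$ is just the uniform average, and the interest lies in the next term. Let $A$ be an edge-signed graph with two distinct eigenvalues $\lambda_1,\lambda_2$, and put $\kappa=-\lambda_1\lambda_2$. The main theorem of [MOP19] says that random $c$-constraint-regular instances of $A$ have SDP value
$$\mathsf s(c)=\frac{\lambda_1+\lambda_2+2\sqrt{(c-1)\kappa}}{c\kappa}.$$

**Theorem 1.2.** *Fix a two-eigenvalue constraint $A$ and $\delta>0$. For every sufficiently large $c$, a random $c$-constraint-regular instance $\mathcal I$ whp satisfies*
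$$(1-\delta)\,\mathsf s(c)\le\mathrm{QVal}(\mathcal I)\le\mathsf s(c)+o_n(1).$$

This covers $\mathrm{Sort}_4$, NAE-3SAT and $\mathrm{Forrelation}_k$. The same proof shows that Max-Cut on a random $d$-regular graph has quantum value $\frac12+\frac{1\pm o_d(1)}{\sqrt d}$, with the two ends of every edge commuting.

Both theorems limit certification unconditionally. Consider a noncommutative sum-of-squares proof that uses commutation only within constraints. Any bound it proves also bounds $\mathrm{QVal}$. So no such proof, *of any degree*, improves on the SDP by more than the errors above. Both theorems follow from one deterministic statement.

**Theorem 1.3** (informal; see Theorem 2.3). *Place a finite probability space at each vertex of a graph, with adjacent spaces sharing a marginal. Suppose that the resulting Markov chain forgets its starting state along every nonbacktracking walk of length $R$. If the girth is at least $8R$, then all the spaces are realized simultaneously by measurements in a single algebra with a trace.*

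Our construction is infinite-dimensional, and we do not know whether finite-dimensional strategies come close to it. Also, Theorem 1.2 is asymptotic in $c$. It does not decide, for example, whether the SDP threshold $4+2\sqrt2$ for $\mathrm{Sort}_4$ is the quantum threshold.

### 1.2 Sketch of our techniques

On a tree, compatible marginals can be glued into a Markov random field. On a random instance no such distribution need exist, so we glue Hilbert spaces instead.

We start with one vector and enlarge the space in rounds. In each round, every vertex adds the vectors it needs to make its measurement projective. We must then choose inner products between the vectors added by different vertices, and we use those that would hold on a tree. An operator-valued Ihara–Bass formula shows that the resulting Gram matrix is positive semidefinite (Section 3). The key point is that the distance over which new vectors are correlated does not grow from round to round (Section 4).

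The limit is a representation with a distinguished state, which we must show is a trace. We read a product of operators as a closed walk. The product splits into a part that can be rewritten along shorter walks and a part on which the state vanishes (Section 5).

Theorem 1.1 follows quickly, because a pairwise uniform constraint forgets in one step. For Theorem 1.2 we need correlations that reach the spectral bound and still vanish exactly at a finite distance. We obtain them by revealing each Boolean variable gradually, along a martingale with constant conditional variance (Section 6).

Several ingredients have antecedents. The extension rule is the one obeyed by amalgamated free products [VDN92]. Deducing positivity from an Ihara–Bass formula is familiar from the Bethe Hessian [WF09]. Section 5 imitates Dehn's algorithm and Greendlinger's lemma [LS77]. Section 6 is modeled on incremental message passing [Mon19, AMS23], with Brownian motion replaced by a discrete form of the parabolic Azéma martingale [Éme89].

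### 1.3 Relationship to the work of Slofstra–Zhang

The closest earlier result is that of Slofstra and Zhang [SZ24]. They use small cancellation to construct operator solutions of linear systems with invertible coefficients, at least three variables per equation, and hypergraph girth at least six. On instances of large girth, this already gives perfect operator assignments for 3XOR, and hence for 3SAT. Their girth requirement is weaker than ours.

Their argument takes place in the solution group, whose regular representation supplies positivity and a trace. A general constraint has no such group. For example, delete the constant column of a normalized Hadamard matrix of order $12$, and let $P$ accept the twelve rows. This predicate is pairwise uniform on $11$ bits. It contains no pairwise uniform affine subspace, since that would need at least $16$ points. At large constant density its random instances have classical value below $1\%$, while Theorem 1.1 gives quantum value $1$.

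Theorem 1.3 can be viewed as a counterpart, for probability spaces, of the developability of nonpositively curved complexes of groups [BH99].

## 2 Preliminaries

### 2.1 CSPs and their relaxations

A constraint $f$ consists of $r$ distinct variables, with values in $\mathbb Z_q$, and a payoff $P_f:\mathbb Z_q^f\to[-1,1]$. The *constraint graph* joins each constraint to its variables.

The basic SDP chooses vectors $z_{v,a}$ and distributions $\mu_f$ on $\mathbb Z_q^f$ such that
$$\langle z_{u,a},z_{v,b}\rangle=\Pr_{x\sim\mu_f}[x_u=a,\ x_v=b]\qquad\text{for all }u,v\in f,\text{ including }u=v.$$
Its value $\mathrm{SDP}(\mathcal I)$ is the maximum of $\operatorname{avg}_f\mathbf E_{\mu_f}P_f$.

### 2.2 Quantum games

A *tracial algebra* is a unital $C^*$-algebra $\mathcal M$ with a state $\tau$ satisfying $\tau(ab)=\tau(ba)$.

**Definition 2.1.** An *operator assignment* is a family of projections $X_{v,a}$ in a tracial algebra such that $\sum_aX_{v,a}=1$ for every $v$, and such that $X_{u,a}$ and $X_{v,b}$ commute whenever $u$ and $v$ share a constraint. It gives each constraint the distribution
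$$\mu_f(x)=\tau\Big(\prod_{v\in f}X_{v,x_v}\Big).$$
The supremum of $\operatorname{avg}_f\mathbf E_{\mu_f}P_f$ over operator assignments is $\mathrm{QVal}(\mathcal I)$.

Under the inner product $\tau(XY)$, the projections form an SDP solution. Hence $\mathrm{QVal}\le\mathrm{SDP}$.

An operator assignment also gives a commuting-operator strategy for the constraint–variable game. The players share the vector $1\in L^2(\mathcal M,\tau)$. Alice measures her constraint by left multiplication, and Bob measures his variable by right multiplication. Their answers always agree, and Alice's answer has law $\mu_f$.

### 2.3 Random instances

In Theorem 1.1 the constraints are independent. Each has a uniformly random tuple $(v_1,\dots,v_r)$ of distinct variables and uniformly random shifts $t_1,\dots,t_r\in\mathbb Z_q$. Its payoff is $P(x_{v_1}+t_1,\dots,x_{v_r}+t_r)$.

In Theorem 1.2 the alphabet is $\{\pm1\}$. The *atom* $A$ is a symmetric $r\times r$ matrix with entries in $\{0,\pm1\}$, zero diagonal, and two distinct eigenvalues. Since $A^2=(\lambda_1+\lambda_2)A+\kappa I$, every row has $\kappa$ nonzero entries. The payoff is $x^\top Ax/(r\kappa)$.

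As in [MOP19], the constraint graph is a random $n$-lift of $K_{r,c}$. A variable in the $i$th group occupies position $i$ in all its constraints, and each occurrence is negated at random. We write $A_f$ for the resulting signed copy of $A$, indexed by the variables of $f$.

We use [MOP19] in the following form: whp, all families of unit vectors $(z_v)$ satisfy
$$\operatorname*{avg}_f\ \frac1{r\kappa}\sum_{u,v\in f}A_f[u,v]\langle z_u,z_v\rangle\le\mathsf s(c)+o_n(1).\tag{1}$$

### 2.4 Local models

**Definition 2.2.** A *local model* on a finite simple graph $G$ assigns a finite probability space $\Omega_v$ to each vertex and $\Omega_e$ to each edge. It also assigns a measure-preserving map $\Omega_v\to\Omega_e$, written $\omega\mapsto\omega|_e$, to each incidence. All points have positive mass.

We denote all these measures, and their expectations, by $\mu$. Let $\mathcal A_v$ and $\mathcal A_e$ be the algebras of complex functions on $\Omega_v$ and $\Omega_e$. For $e\ni v$ we have an inclusion $\mathcal A_e\subseteq\mathcal A_v$ and a conditional expectation $E_e:\mathcal A_v\to\mathcal A_e$.

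A walk $p=(v_0,\dots,v_\ell)$ has edges $e_t=v_{t-1}v_t$. Put
$$E_p=E_{e_\ell}\cdots E_{e_1}:\mathcal A_{v_0}\to\mathcal A_{e_\ell}\subseteq\mathcal A_{v_\ell}.$$
The model has *range* $R\ge1$ if $E_pa=\mu(a)$ for all $a$ and all nonbacktracking walks $p$ of length $R$. The same then holds for longer nonbacktracking walks.

**Theorem 2.3.** *Suppose that $G$ has girth at least $8R$ and carries a local model of range $R$. Then there are a tracial algebra $(\mathcal M,\tau)$ and unital $*$-homomorphisms $\pi_v:\mathcal A_v\to\mathcal M$ such that $\tau\circ\pi_v=\mu$, and $\pi_u=\pi_v$ on $\mathcal A_e$ for every edge $e=uv$.*

We prove this in Sections 3–5. By taking tensor products over components, we may assume that $G$ is connected. We use the girth in two ways:

- Two distinct nonbacktracking walks with the same endpoints have total length at least $8R$.
- Every ball $B(v,\rho)$ with $\rho\le3R$ induces a tree.

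### 2.5 Operator theory

**Definition 2.4.** A *partial representation* is a finite-dimensional Hilbert space $K$ with unital positive maps $\Phi_v:\mathcal A_v\to B(K)$, such that $\Phi_u=\Phi_v$ on $\mathcal A_e$ for every edge $e=uv$.

Let $K_v\supseteq K$ be the minimal Naimark dilation of $\Phi_v$. It carries a representation of $\mathcal A_v$ and is spanned by the vectors $a\xi$, for $a\in\mathcal A_v$ and $\xi\in K$, with
$$\langle b\eta,a\xi\rangle=\langle\eta,\Phi_v(\bar ba)\xi\rangle.$$
For $e=uv$, the span $K_e=\mathcal A_eK$ is the same whether formed in $K_u$ or in $K_v$. Let $\Pi_e$ denote the orthogonal projection onto it from either space.

**Fact 2.5.** *Let $e\ni v$.*

*(a) If $\xi\in K$ satisfies $\Phi_v(a)\xi=\Phi_v(E_ea)\xi$ for all $a\in\mathcal A_v$, then $\Pi_e(a\xi)=(E_ea)\xi$ for all $a\in\mathcal A_v$.*

*(b) If $M\subseteq K$ is invariant under $\Phi_v(\mathcal A_v)$, then $\mathcal A_vM\perp\mathcal A_v(K\ominus M)$ and $\Pi_e(\mathcal A_vM)\subseteq\mathcal A_eM$.*

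*Proof.* For (a), take $b\in\mathcal A_e$ and $\eta\in K$. Then
$$\langle b\eta,a\xi\rangle=\langle\eta,\Phi_v(\bar b\,E_ea)\xi\rangle=\langle b\eta,(E_ea)\xi\rangle.$$
In (b), orthogonality is immediate from the inner product. The inclusion follows because $K_e=\mathcal A_eM\oplus\mathcal A_e(K\ominus M)$. ∎

For a walk $p$, put $\Pi_p=\Pi_{e_\ell}\cdots\Pi_{e_1}:K_{v_0}\to K_{v_\ell}$. Its adjoint corresponds to the reversed walk. It fixes $K$ pointwise. Writing $N_v=K_v\ominus K$, it therefore restricts to a map $T_p:N_{v_0}\to N_{v_\ell}$.

**Definition 2.6.** The partial representation is *thin* if $T_p=0$ for every nonbacktracking walk $p$ of length $2R$.

## 3 An Ihara–Bass formula for gluing Hilbert spaces

Fix a thin partial representation $K$.

**Lemma 3.1.** *There is a Hilbert space $K^+$, spanned by isometric copies of the $K_v$ sharing the subspace $K$, with the following properties.*

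1. *If $p$ is a nonbacktracking walk from $u$ to $v$ of length at most $6R$, then the orthogonal projection from $K_u$ to $K_v$ is $\Pi_p$.*
2. *If $\operatorname{dist}(u,v)\ge2R$, then $N_u\perp N_v$.*

*Proof.* On $\bigoplus_vN_v$, let $\mathsf T_\ell$ be the sum of $T_p$ over nonbacktracking walks of length $\ell$, so that $\mathsf T_0=I$. Let $\mathsf D$ act on $N_v$ as $\sum_{e\ni v}\Pi_e$.

Crossing an edge $e$ and returning applies $\Pi_e$. If a walk has just arrived along $e$, this projection acts as the identity. Separating the backtracking steps from the others therefore gives
$$\mathsf T_1^2=\mathsf T_2+\mathsf D,\qquad \mathsf T_1\mathsf T_\ell=\mathsf T_{\ell+1}+(\mathsf D-I)\mathsf T_{\ell-1}\quad(\ell\ge2).$$
By thinness, $\mathsf G(t)=\sum_\ell t^\ell\mathsf T_\ell$ is a polynomial. The recurrences say that
$$\big(I-t\mathsf T_1+t^2(\mathsf D-I)\big)\,\mathsf G(t)=(1-t^2)I.$$
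Thus the self-adjoint operator $\mathsf G(t)$ is invertible for $0\le t<1$. It equals $I$ at $t=0$, so by continuity $\mathsf G(1)\succeq0$.

Let $N$ be the Hilbert space with Gram operator $\mathsf G(1)$, and set $K^+=K\oplus N$. Suppose $p$ is as in (1), possibly of length zero. Every other nonbacktracking walk from $u$ to $v$ has length at least $2R$, so the corresponding block of $\mathsf G(1)$ is exactly $T_p$. This proves (1) and shows that the copies are isometric. For (2), every term in the block vanishes. ∎

For $e=uv$, property (1) shows that the copies of $K_e$ inside $K_u$ and $K_v$ coincide in $K^+$.

## 4 Construction of the operators

### 4.1 Extending a partial representation

For $e\ni u$, write $M(u,e)=K_u\ominus K_e$. This space is invariant under the action of $\mathcal A_e$ on $K_u$.

Let $S$ be a ball of radius at most $3R$, and let $v\in S$. For $u\in S\setminus\{v\}$, let $e(u)$ be the first edge of the path from $u$ to $v$ in the tree $S$. Let $Z_S$ be the orthogonal complement of $\sum_{u\in S}K_u$ in $K^+$. Then
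$$K^+=K_v\ \oplus\bigoplus_{u\in S\setminus\{v\}}M(u,e(u))\ \oplus\ Z_S.\tag{2}$$
The summands span by induction on the distance from $v$. For orthogonality, suppose that $u'\ne u$ is no farther from $v$ than $u$ is, within $S$. The path from $u$ to $u'$ begins with $e(u)$. Lemma 3.1 therefore gives $M(u,e(u))\perp K_{u'}$.

Write $E_{v\to u}$ for $E_p$, where $p$ is the path from $v$ to $u$ in $S$. Taking $S=B(v,R)$, define
$$\Phi_v^+(a)=\begin{cases}a&\text{on }K_v,\\ E_{v\to u}a&\text{on }M(u,e(u)),\\ \mu(a)&\text{on }Z_S.\end{cases}\tag{3}$$
The middle line makes sense because $E_{v\to u}a\in\mathcal A_{e(u)}$.

Formula (3) remains valid for any ball $S\supseteq B(v,R)$ of radius at most $3R$. Indeed, the additional summands lie in $Z_{B(v,R)}$, and for them $E_{v\to u}a=\mu(a)$ by the range assumption.

**Lemma 4.1.** *The maps $\Phi_v^+$ make $K^+$ a thin partial representation.*

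*Proof.* Each block in (3) is unital and positive.

To check agreement on an edge $e=vv'$, take $a\in\mathcal A_e$ and use $S=B(v,R+1)$ for both endpoints. On $K_e\oplus M(v,e)\oplus M(v',e)$, both maps are the given action of $a$. All other summands are the same for the two endpoints. On them, $E_{v\to u}a=E_{v'\to u}a$ because $E_ea=a$.

For thinness, let $p=(v_0,\dots,v_{2R})$ be nonbacktracking. The ball $S=B(v_R,2R)$ contains every $B(v_i,R)$. If $u\in S$ is off $p$, its edge $e(u)$ toward $v_i$ does not depend on $i$. Hence
$$K^+=Y\ \oplus\bigoplus_{u\in S\setminus p}M(u,e(u))\ \oplus\ Z_S,\qquad Y=\sum_iK_{v_i},$$
and every summand $M$ is invariant under every $\Phi_{v_i}^+$.

Now work in the dilations of $K^+$. By Fact 2.5(b), the map $\Pi_p^+$ is the orthogonal direct sum of its restrictions $\mathcal A_{v_0}M\to\mathcal A_{v_{2R}}M$. Each restriction fixes $M$ and sends the complement of $M$ to the complement of $M$. We need it to vanish on that complement. It suffices to show that the restriction, or its adjoint, has range in $K^+$.

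*Case 1: $M=Z_S$, or $M=M(u,e(u))$ where the branch containing $u$ meets $p$ at some $v_j$ with $j\ge R$.* By (3), every $\xi\in M$ satisfies the hypothesis of Fact 2.5(a) at $(v_i,e_{i+1})$ for each $i<R$. The first $R$ steps therefore send $a\xi$ to
$$(E_{e_R}\cdots E_{e_1}a)\xi=\mu(a)\xi\in K^+.$$
The remaining steps fix this vector.

*Case 2: the branch meets $p$ at $v_j$ with $j<R$.* Apply Case 1 to the reversed walk.

*Case 3: $M=Y$.* We have $Y=K_{v_0}\oplus\bigoplus_{j\ge1}M(v_j,e_j)$. If $\xi\in K_{v_0}$, then $a\xi$ already lies in $K^+$, since $\Phi_{v_0}^+$ restricts to a representation on $K_{v_0}$. If $\xi\in M(v_j,e_j)$, then Fact 2.5(a) applies to the first $j$ steps. They send $a\xi$ to $(E_{v_0\to v_j}a)\xi$, which lies in $K_{v_j}\subseteq K^+$. Again, the remaining steps fix it. ∎

### 4.2 Passing to the limit

Start with $K^0=\mathbb C\psi$, where $\psi$ is a unit vector, and $\Phi_v^0(a)=\mu(a)$. Here $K_v^0=L^2(\Omega_v)$ and $\Pi_p=E_p$, so $K^0$ is thin. Set $K^{k+1}=(K^k)^+$. Then
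$$K^k\subseteq K_v^k\subseteq K^{k+1}\subseteq K_v^{k+1}.$$
By the first line of (3), the representation of $\mathcal A_v$ on $K_v^{k+1}$ extends the one on $K_v^k$.

We obtain representations $\pi_v$ on the completion of $\bigcup_kK^k$, and they agree on the edge algebras. From now on we omit $\pi_v$ from the notation. Let $\mathcal M$ be the $C^*$-algebra they generate, and put
$$\tau(b)=\langle\psi,b\psi\rangle.$$
This state restricts to $\mu$ on each $\mathcal A_v$. It remains to show that it is a trace.

## 5 Greendlinger's lemma for local models

### 5.1 Walks and shortcuts

Fix a closed walk $\gamma=(v_0,\dots,v_\ell)$ with $\ell>0$. It may backtrack. Let $\Omega_\gamma$ be the set of sequences $\omega=(\omega_0,\dots,\omega_\ell)$ with $\omega_t\in\Omega_{v_t}$ and $\omega_{t-1}|_{e_t}=\omega_t|_{e_t}$. On this set define
$$\mu_\gamma(\omega)=\mu(\omega_\ell)\prod_{t<\ell}\frac{\mu(\omega_t)}{\mu(\omega_t|_{e_{t+1}})},\qquad w(\omega)=\tau(\mathbf 1_{\omega_\ell}\cdots\mathbf 1_{\omega_0}).$$
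The first is the law of the Markov chain along $\gamma$. The product of projections in the second vanishes for sequences outside $\Omega_\gamma$.

A *shortcut* is a pair $I=(i,j)$ with $0\le i<j\le\ell$ and $\operatorname{dist}(v_i,v_j)<j-i$. Let $\mathcal X_I$ be the space of functions on $\Omega_\gamma$ that depend only on the coordinates $\omega_t$ with $t\le i$ or $t\ge j$.

**Lemma 5.1.** *The function $w/\mu_\gamma$ lies in $\sum_I\mathcal X_I$, where $I$ ranges over shortcuts.*

*Proof.* We expand $\mathbf 1_{\omega_\ell}\cdots\mathbf 1_{\omega_0}\psi$ into terms, applying one projection at a time.

**The expansion.** Each term has a *level* $k$ and a *source* $M\subseteq K^k$. Initially there is one term, $\psi$, with level $0$ and source $\mathbb C\psi$.

After $\mathbf 1_{\omega_t}$ is applied, a term will lie in $\mathcal A_{v_t}M\subseteq K^k_{v_t}$. If $t<\ell$, we split it in two. Its projection onto $K^k_{e_{t+1}}$ keeps the same level and source. The remainder is *renewed at time $t$*. Its level becomes $k+1$, and its source becomes $K^k_{v_t}\ominus K^k_{e_{t+1}}$, the space in which it lies.

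Consider a term last renewed at time $s$. Call $t>s$ *safe* if both of the following hold:

- The subwalk from $v_s$ to $v_t$ is nonbacktracking.
- Either $t-s\le3R$ or $\operatorname{dist}(v_s,v_t)>3R$.

At a safe time,
$$\Phi^k_{v_t}(a)\zeta=(E_{e_{s+1}}\cdots E_{e_t}a)\zeta\qquad(a\in\mathcal A_{v_t},\ \zeta\in M).\tag{4}$$
If $t-s\le3R$, this is (3) with $S=B(v_t,3R)$. Otherwise, Lemma 3.1(2) puts $M$ inside $Z_{B(v_t,R)}$, and both sides equal $\mu(a)\zeta$. For the term that is never renewed, we declare all times safe; there $\Phi^0_{v_t}(a)\psi=\mu(a)\psi$.

In each case $M$ is invariant under $\Phi^k_{v_t}$. Fact 2.5(b) then puts the projected term in $\mathcal A_{e_{t+1}}M$, so the expansion can continue.

When a term reaches its first unsafe time, we *freeze* it: the remaining projections are applied with no further splitting. The list of terms, and the times at which they freeze, depend on $\gamma$ but not on $\omega$. We now take the inner product of each term with $\psi$.

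**The term that is never renewed.** Here all the splitting projections are conditional expectations, and the contribution is $\mu_\gamma(\omega)$. The constant function $1$ belongs to $\mathcal X_{(0,\ell)}$, and $(0,\ell)$ is a shortcut because $\gamma$ is closed.

**Renewed terms that never freeze.** Such a term ends in $\mathcal A_{v_\ell}M$, where $M$ is invariant under $\Phi^k_{v_\ell}$ and orthogonal to $\psi$. It contributes zero by Fact 2.5(b).

**Frozen terms.** Let $s$ be the last renewal and $j$ the first unsafe time. Then $j\ge s+2$. We choose a shortcut $(i,j)$ such that Fact 2.5(a) applies to all vectors of $M$ at $(v_t,e_{t+1})$, for every $i<t<j$.

- If the walk backtracks, so that $e_j=e_{j-1}$, take $i=j-2$. Then $v_i=v_j$, and (4) gives the required hypothesis at $t=j-1$.
- Otherwise $j-s>3R$ and $\operatorname{dist}(v_s,v_j)\le3R$. The girth forces $j-s\ge5R$. Take $i=s+R-1$. Then $\operatorname{dist}(v_i,v_j)<4R<j-i$. For $i<t<j$, the right side of (4) is $\mu(a)\zeta$, which again gives the hypothesis.

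Just before $\mathbf 1_{\omega_{i+1}}$ is applied, the term is a sum of vectors $b\zeta$ with $b\in\mathcal A_{e_{i+1}}$ and $\zeta\in M$. This sum depends only on $\omega_0,\dots,\omega_i$. We have
$$E_{e_{t+1}}\mathbf 1_{\omega_t}=\frac{\mu(\omega_t)}{\mu(\omega_t|_{e_{t+1}})}\,\mathbf 1_{\omega_t|_{e_{t+1}}}.$$
So for $\omega\in\Omega_\gamma$, the steps $i<t<j$ turn $b\zeta$ into
$$\Bigg(\prod_{i<t<j}\frac{\mu(\omega_t)}{\mu(\omega_t|_{e_{t+1}})}\Bigg)\,b(\omega_i|_{e_{i+1}})\,\mathbf 1_{\omega_j|_{e_j}}\zeta.$$
The coordinates strictly between $i$ and $j$ enter only through the displayed product. They enter $\mu_\gamma$ through exactly the same product. Thus this term's contribution to $w/\mu_\gamma$ lies in $\mathcal X_{(i,j)}$. ∎

### 5.2 The state is a trace

*Proof of Theorem 2.3.* Fix a vertex $v_0$ and $a\in\mathcal A_{v_0}$. For a closed walk $\gamma$ at $v_0$ and a function $F$ on $\Omega_\gamma$, write
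$$[F]=\sum_{\omega\in\Omega_\gamma}F(\omega)\,\mathbf 1_{\omega_\ell}\cdots\mathbf 1_{\omega_0}.$$
Every product of elements of the vertex algebras has this form: insert identity operators along connecting paths. We prove $\tau(a[F])=\tau([F]a)$ by induction on $\ell$. When $\ell=0$, this is the commutativity of $\mathcal A_{v_0}$.

For $\ell>0$, write $F=F_0+\sum_IF_I$, where $F_I\in\mathcal X_I$ and $F_0$ is orthogonal to every $\mathcal X_I$ in $L^2(\mu_\gamma)$.

Consider $F_I$ with $I=(i,j)$. Extend it to all sequences as a function of the same coordinates. This does not change $[F_I]$, since incompatible sequences contribute zero. Summing over the coordinates between $i$ and $j$ now replaces their projections by identities. So $[F_I]$ can be written along the shorter closed walk that goes from $v_i$ to $v_j$ by a geodesic. The induction hypothesis applies to it.

Each $\mathcal X_I$ is closed under complex conjugation, and under multiplication by functions of $\omega_0$ or $\omega_\ell$. Hence $a(\omega_\ell)F_0$ and $a(\omega_0)F_0$ are also orthogonal to every $\mathcal X_I$. By Lemma 5.1,
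$$\tau(a[F_0])=\mathbf E_{\mu_\gamma}\big[a(\omega_\ell)F_0\cdot w/\mu_\gamma\big]=0,$$
and likewise $\tau([F_0]a)=0$. This completes the induction.

The algebras $\mathcal A_{v_0}$ generate $\mathcal M$, so $\tau$ is a trace. ∎

## 6 Local models for two-eigenvalue atoms

**Proposition 6.1.** *Fix an atom $A$ and $\delta>0$. There is an $R$ such that the following holds for all large $c$. Suppose that an instance consists of signed copies of $A$, and that each variable occurs at most $c$ times, always in the same position. If its constraint graph has girth at least $8R$, then*
$$\mathrm{QVal}\ge(1-\delta)\frac2{\sqrt{c\kappa}}.$$

Fix a large integer $L$ and a small $\beta>0$, and put
$$\theta=\sqrt{\frac{1-2\beta}{c\kappa}}.$$
In this section $c\to\infty$, and implicit constants depend only on $A$, $L$ and $\beta$.

### 6.1 A Boolean martingale

A *trajectory* is a sequence $y=(y^1,\dots,y^L)\in\{\pm1\}^L$. Let $\nu$ be the law of the Markov chain in which $y^1$ is uniform and
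$$\mathbf E[y^j\mid y^{j-1}]=\sqrt{\tfrac{j-1}{j}}\;y^{j-1}.$$
This law has full support and is symmetric under negation. Put $\varepsilon^1=y^1$ and $\varepsilon^j=\sqrt j\,y^j-\sqrt{j-1}\,y^{j-1}$. Then
$$\mathbf E[\varepsilon^j\mid\text{past}]=0,\qquad \mathbf E[(\varepsilon^j)^2\mid\text{past}]=1,\qquad y^L=\frac1{\sqrt L}\sum_j\varepsilon^j.\tag{5}$$

Each variable $v$ will have a trajectory $y_v$, and its value will be $x_v=y_v^L$. The *state* $\omega_f$ of a constraint is the list of trajectories of its variables. Define functions of this state by $h_{f,v}^0=0$ and
$$h_{f,v}^j=\sum_{u\in f}A_f[v,u]\big(\varepsilon_u^j-\theta h_{f,u}^{j-1}\big).$$

### 6.2 Dynamics on chains

A *chain* is a sequence of constraints $f_1,\dots,f_k$ in which consecutive constraints share exactly one variable and other pairs share none.

We generate the trajectories of its variables in $L$ rounds. In round $j$ the variables move independently, given the past. Variable $v$ uses the transition probabilities of $\nu$, multiplied by
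$$D_v^j=\begin{cases}1+\theta\varepsilon_v^jh&\text{if $v$ lies in one constraint $f$ of the chain},\\[2pt] 1+\theta\varepsilon_v^j(h+h')+\theta^2\big((\varepsilon_v^j)^2-1\big)hh'&\text{if $v$ lies in two, $f$ and $f'$}.\end{cases}$$
Here $h=h_{f,v}^{j-1}$ and $h'=h_{f',v}^{j-1}$. By (5), these are valid transition probabilities when $\theta$ is small.

**Lemma 6.2.**

*(a) Removing an end constraint gives the law of the shorter chain as a marginal. In a one-constraint chain, each trajectory has law $\nu$.*

*(b) The states $\omega_{f_1},\dots,\omega_{f_k}$ form a Markov chain.*

*(c) If $k\ge2L+1$, then $\omega_{f_1}$ and $\omega_{f_k}$ are independent.*

*Proof.* Let $f$ be an end constraint and $v$ its shared variable, or any of its variables if $k=1$. Fix the whole trajectory of $v$. Run the other variables of $f$ by their rule, reading the signs of $v$ from this trajectory.

In this process $\mathbf E[\varepsilon_u^j\mid\text{past}]=\theta h_{f,u}^{j-1}$ for $u\ne v$. Since $A_f[v,v]=0$, the $h_{f,v}^j$ are martingale differences. Consequently, for any constants $a_j,b_j$,
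$$\mathbf E\prod_j\big(a_j+b_jh_{f,v}^{j-1}\big)=\prod_ja_j.$$
Once the retained trajectories are fixed, $\prod_jD_v^j$ has this form. Integrating out $f\setminus\{v\}$ therefore amounts to setting $h=0$ in each $D_v^j$. This proves (a).

For (b), the joint law is a product of functions of consecutive pairs of states.

For (c), give each variable its own independent source of randomness. Information crosses at most one constraint per round. So $\omega_{f_1}$ depends only on the sources in $f_1,\dots,f_L$, and $\omega_{f_k}$ only on those in $f_{k-L+1},\dots,f_k$. These sets are disjoint. ∎

### 6.3 From pairs to stars

The dynamics cannot simply be run with $c$ constraints at a variable, because the factors $D_v^j$ could become negative. But a local model only needs a joint law for those $c$ states whose *pair* marginals are correct.

**Lemma 6.3.** *Fix a finite set $\Sigma$ and constants $p_0,\beta,B>0$, and let $c$ be sufficiently large. Let $p$ be a distribution on $\Sigma$ with all masses at least $p_0$. Let $g:\Sigma^2\to\mathbb R$ be symmetric, with $p$-mean zero in each argument and $|g|\le B/c$. Suppose that $cg\succeq-(1-\beta)I$ as an integral operator on $L^2(p)$. Then some distribution on $\Sigma^c$ has all its pair marginals equal to $(1+g)(p\otimes p)$.*

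*Proof.* We choose a random vector of counts $N\in\mathbb Z_{\ge0}^\Sigma$ with sum $c$, and arrange the corresponding multiset in uniformly random order. The pair marginals are correct if $\mathbf EN=cp$ and $N$ has covariance matrix
$$\Gamma_{ab}=c\,(p_a\mathbf 1_{a=b}-p_ap_b)+c(c-1)\,p_ap_b\,g(a,b).$$
This matrix annihilates constants and has norm $O(c)$. It also satisfies $\phi^\top\Gamma\phi\ge\beta c\operatorname{Var}_p(\phi)$. So its eigenvalues on the sum-zero subspace are all of order $c$.

Let $\Gamma'$ be any positive semidefinite matrix of norm $O(c)$ on that subspace. Multiplying scaled eigenvectors by independent signs gives a centered vector $Y$ with covariance $\Gamma'$ and $|Y|=O(\sqrt c)$. Round all but one coordinate of $cp+Y$ to neighboring integers, without bias, and choose the last to keep the sum $c$. The result is nonnegative, has mean $cp$, and has covariance $\Gamma'+O(1)$.

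The covariances attainable with mean $cp$ form a compact convex set. We have shown that it comes within $O(1)$ of every point of a ball of radius $\Omega(c)$ about $\Gamma$, among symmetric matrices on the sum-zero subspace. No hyperplane can then separate it from $\Gamma$, so it contains $\Gamma$. ∎

**Lemma 6.4.** *For large $c$ and every variable $v$, the states of the constraints containing $v$ have a joint law in which they share the trajectory $y_v$, each state has its one-constraint law, and each pair has its two-constraint law.*

*Proof.* Negating a trajectory together with its row and column of $A_f$ leaves the dynamics unchanged. Since $v$ always occupies the same position, we may thus identify all the constraints at $v$ by negating their other variables.

Condition on $y_v$. Let $p$ be the conditional law of the other $r-1$ trajectories in a one-constraint chain. It has density $1+O(\theta)$ with respect to $\nu^{\otimes(r-1)}$.

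In a two-constraint chain, the conditional density with respect to $p\otimes p$ is
$$1+g=\prod_{j=1}^L\left(1-\frac{\theta^2h_{f,v}^{j-1}h_{f',v}^{j-1}}{(1+\theta\varepsilon_v^jh_{f,v}^{j-1})(1+\theta\varepsilon_v^jh_{f',v}^{j-1})}\right).$$
Hence
$$g=-\theta^2\sum_{j=1}^{L-1}h_{f,v}^jh_{f',v}^j+O(\theta^3).$$
The kernel $g$ is symmetric, and it is centered by Lemma 6.2(a).

We have $h_{f,v}^j=\sum_uA_f[v,u]\varepsilon_u^j+O(\theta)$. By (5), the Gram matrix of these functions in $L^2(p)$ is $\kappa I+O(\theta)$. Therefore
$$cg\succeq-\big(c\theta^2\kappa+O(\theta)\big)I\succeq-(1-\beta)I.$$
Apply Lemma 6.3 for each $y_v$, and draw $y_v$ from $\nu$. If $v$ has fewer than $c$ constraints, take a marginal. ∎

### 6.4 The value of the model

*Proof of Proposition 6.1.* We define a local model on the constraint graph. A constraint $f$ and all its incident edges carry the state $\omega_f$, with its one-constraint law. A variable carries the joint law from Lemma 6.4, restricted to its support.

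Put $R=4L+2$. A nonbacktracking walk of length $R$ visits a chain of at least $2L+1$ constraints. By Lemmas 6.2(a,b) and 6.4, the Markov chain along this walk gives their states the law of Section 6.2. The first and last are independent by Lemma 6.2(c). Thus the model has range $R$.

Apply Theorem 2.3. The sign $x_v=y_v^L$ becomes a single observable, lying in the commutative algebra of every constraint containing $v$. This gives an operator assignment.

The one-constraint law has density
$$1+\theta\sum_{u,v\in f}A_f[u,v]\sum_{j=2}^L\varepsilon_v^j\varepsilon_u^{j-1}+O(\theta^2)$$
with respect to $\nu^{\otimes r}$. By (5), for $u\ne v$,
$$\mathbf E[x_ux_v]=2\theta\Big(1-\frac1L\Big)A_f[u,v]+O(\theta^2).$$
Every constraint therefore has expected payoff
$$2\theta\Big(1-\frac1L\Big)+O(\theta^2)=\Big(1-\frac1L\Big)\sqrt{1-2\beta}\,\frac2{\sqrt{c\kappa}}+O\Big(\frac1c\Big).$$
Choose $L$ and $\beta$ in terms of $\delta$, and then take $c$ large. ∎

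## 7 The quantum value for random CSPs

### 7.1 Arbitrary constraints

Let $\mu^*$ attain $\mathrm{pw}(P)$. For each constraint $f$, let $\mu_f$ be the translate of $\mu^*$ that undoes its shifts. Then $\mu_f$ is pairwise uniform and $\mathbf E_{\mu_f}P_f=\mathrm{pw}(P)$.

Put $\mu_f$ at each constraint, and put the uniform law on $\mathbb Z_q$ at each variable and edge. Passing through a constraint from one edge to another replaces any function by its mean. So this local model has range $3$, and Theorem 2.3 handles every instance whose constraint graph has girth at least $24$. Random instances have some shorter cycles, which we now absorb.

*Proof of Theorem 1.1.*

**Short cycles are isolated.** Whp, no subgraph of the constraint graph with at most $120$ edges has more edges than vertices. Indeed, a minimal such subgraph has minimum degree at least two. If it has $a$ constraints, $b$ variables and $e$ edges, then $a\le60$ and $e\ge a+b+1$. The expected number of copies is
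$$O(m^an^{b-e})=O\big((m/n)^{60}/n\big)=o(1),$$
and there are boundedly many shapes.

Call a cycle *short* if its length is below $40$. On the event above, distinct short cycles are more than $40$ apart. Also, no path or cycle of length at most $40$ leaves a short cycle and returns to it. Contracting every short cycle therefore gives a simple graph $G$ of girth at least $40$.

**The local model.** Consider a short cycle with constraints $f_1,\dots,f_k$, where $k\ge2$. Consecutive constraints meet in the $k$ cycle variables, and all their other variables are distinct. Give an assignment $x$ to all these variables the weight
$$q^k\prod_{i=1}^k\mu_{f_i}(x|_{f_i}).$$
By pairwise uniformity, summing out the private variables of $f_i$ replaces its factor by $q^{-2}$. The marginal on $f_1$ is thus
$$q^k\cdot q^{k-2}\cdot q^{-2(k-1)}\,\mu_{f_1}=\mu_{f_1},$$
and likewise for each $f_i$. In particular, the weights form a probability distribution.

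Place this distribution at the contracted vertex, and keep the rest of the model unchanged. Every edge still carries the value of one variable.

A nonbacktracking walk of length $5$ in $G$ has four interior vertices. At most one is contracted, and no two uncontracted variables are adjacent. So one of the four is an uncontracted constraint, and the model has range $5$.

Theorem 2.3 now gives an operator assignment in which every constraint $f$ has distribution $\mu_f$. This proves the lower bound.

**The upper bound.** By linear programming duality, there are functions $Q_{ij}$ on $\mathbb Z_q^2$, each with uniform average zero, such that
$$P(x)\le\mathrm{pw}(P)+\sum_{i<j}Q_{ij}(x_i,x_j).$$
Write $v_{f,i}$ and $t_{f,i}$ for the variables and shifts of $f$. An optimal SDP solution then satisfies
$$m\big(\mathrm{SDP}(\mathcal I)-\mathrm{pw}(P)\big)\le\sum_f\sum_{i<j}\sum_{a,b}Q_{ij}(a+t_{f,i},\,b+t_{f,j})\,\langle z_{v_{f,i},a},z_{v_{f,j},b}\rangle.$$

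All the vectors have norm at most $1$. By Grothendieck's inequality [Gro53], the right side is at most an absolute constant times its maximum with each $\langle z_{u,a},z_{v,b}\rangle$ replaced by $\sigma_{u,a}\sigma'_{v,b}$, where $\sigma,\sigma'\in\{\pm1\}^{qn}$.

For fixed $\sigma,\sigma'$, the $m$ summands are independent and bounded. The random shifts give them mean zero. Hoeffding's inequality and a union bound over the $4^{qn}$ choices show that the maximum is $O(\sqrt{mn})$ whp. ∎

### 7.2 Two-eigenvalue constraints

*Proof of Theorem 1.2.* For the upper bound, apply (1) to the unit vectors $X_{v,+1}-X_{v,-1}$.

For the lower bound, take $R$ from Proposition 6.1 with $\delta/2$ in place of $\delta$. For fixed $c$, a random lift has a bounded expected number of cycles of length below $8R$. So whp only $o(n)$ constraints lie on such cycles.

Delete these constraints and apply the proposition. Then replace each observable occurring in a deleted constraint by the identity. This gives an operator assignment for the whole instance and affects only $o(n)$ constraints. Since
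$$\mathsf s(c)=(1+o_c(1))\frac2{\sqrt{c\kappa}},$$
the theorem follows. ∎

When the atom is a single edge, its two positions are interchangeable. Proposition 6.1 then applies to every signed graph of maximum degree at most $c$ and large girth. Random $d$-regular graphs have $o(n)$ short cycles whp, so the same argument gives the Max-Cut lower bound stated in Section 1.1. The matching upper bound follows from Friedman's theorem [Fri08] that their least eigenvalue is whp at least $-2\sqrt{d-1}-o_n(1)$.
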